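\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\one}{\mathbf 1}
\newcommand{\lt}{\rightsquigarrow}
\allowdisplaybreaks

\begin{document}

\title[Failure of the energy equality]{Almost self-similar collapse and failure of the energy equality for the forced fractional Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q30; 35B44; 76D05}
\keywords{Leray--Hopf solution; energy equality; self-similar scaling; energy concentration}

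\begin{abstract}
We show that Leray--Hopf solutions of the 3-D Navier--Stokes equations with a force in $L^1_tL^2_x$ need not satisfy the energy equality. The result holds for the diffusion $(-\Delta)^\alpha$ with any $0<\alpha<5/4$, including the classical case $\alpha=1$, and this range is sharp. Our solution is smooth until a finite time, at which all of its energy concentrates at one point and disappears. The force and the viscous dissipation can be made arbitrarily small compared with the lost energy. Up to logarithms, the collapse follows the self-similar scaling that preserves the energy. Its forward counterpart is a solution in the energy class which starts from rest and acquires positive energy instantly.
\end{abstract}
\maketitle

\section{Introduction}
We study the energy balance for the incompressible system
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\partial_tu+(-\Delta)^\alpha u+u\cdot\nabla u+\nabla p=f,\\
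&\operatorname{div}u=0,
\end{aligned}\right.\qquad x\in\R^3,\quad \alpha>0 .
\end{equation}
The operator $(-\Delta)^\alpha$ has symbol $|\xi|^{2\alpha}$, so $\alpha=1$ gives the Navier--Stokes equations. The force belongs to $L^1_tL^2_\sigma$, where $L^2_\sigma$ is the space of divergence-free fields in $L^2(\R^3)$.

A \emph{weak solution} is a distributional solution in $L^\infty_tL^2_\sigma\cap L^2_tH^\alpha$ which is weakly continuous in $L^2$. Smooth solutions obey the \emph{energy equality}
\begin{equation}\label{EE}
\frac12\|u(t)\|_2^2+\int_s^t\|(-\Delta)^{\frac\alpha2}u\|_2^2\dd t'
=\frac12\|u(s)\|_2^2+\int_s^t\!\!\int_{\R^3}f\cdot u\dd x\dd t' .
\end{equation}
A \emph{Leray--Hopf solution} is a weak solution which satisfies \eqref{EE} with ``$\le$'' for all $t\ge s$, when $s$ is the initial time and for almost every later $s$. Such solutions exist globally by the method of Leray \cite{Ler}. Two questions go back to that work. Can the inequality be strict? Can a weak solution violate it?

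For $\alpha=1$, equality holds under additional hypotheses, such as $u\in L^4_tL^4_x$ (Lions \cite{Li1}) or $u\in L^3_tH^{5/6}$ (Cheskidov--Friedlander--Shvydkoy \cite{CFS}). Leslie--Shvydkoy \cite{LS} studied the limit of $|u|^2\dd x$ at a first singular time and gave conditions which exclude atoms. In the opposite direction, the solutions of Buckmaster--Vicol \cite{BV} violate the energy balance but are not known to lie in $L^2_tH^1$. Convex integration reaches the Leray--Hopf class for $\alpha<1/3$, with $f=0$ \cite{CDD,DR}. For $\alpha=1$ the closest result is that of Cheskidov--Luo \cite{CL}. They constructed solutions with anomalous dissipation for forces in $L^q_tH^{-1}$, $q<2$, a class too large for Leray's theory. The dissipation anomaly of Bru\`e--De Lellis \cite{BD} concerns a different limit, in which the viscosity tends to zero.

The natural candidates for a singularity are the backward and forward self-similar solutions
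\[
u(x,t)=|t|^{\frac{1-2\alpha}{2\alpha}}\,U\big(x/|t|^{\frac1{2\alpha}}\big).
\]
For $\alpha=1$, backward solutions of finite energy were excluded in \cite{NRS,Ts}. Large forward solutions were constructed by Jia--\v Sver\'ak \cite{JS}, and for fractional diffusion by Lai--Miao--Zheng \cite{LMZ}. Their instability leads to non-uniqueness of Leray--Hopf solutions, first proved with a force in $L^1_tL^2_x$ \cite{ABC,KMS} and then without force \cite{HWY,CIJP}. Blow-up with a force in the energy framework is constructed in \cite{GG}, for solutions which satisfy \eqref{EE}. Blow-up with a smooth force and without force has recently been announced; see the account in \cite{GYSHA}. We know of no earlier Leray--Hopf solution with $\alpha=1$ and $f\in L^1_tL^2_x$ for which \eqref{EE} was shown to fail.

For $\alpha<5/4$ the above scaling cannot produce a jump of the energy, because the energy at scale $|t|^{1/2\alpha}$ is of order $|t|^{(5-4\alpha)/2\alpha}$. The scaling of the Euler equations which preserves the energy is
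\begin{equation}\label{scal}
u(x,t)=|t|^{-\frac35}\,U\big(x/|t|^{\frac25}\big).
\end{equation}
Under \eqref{scal}, $(-\Delta)^\alpha u\in L^1_tL^2_x$ exactly when $\alpha<5/4$. Tao \cite{Tao} realized a cascade close to this scaling for an averaged equation. For the true nonlinearity, we have to move the energy to a smaller scale infinitely many times, with errors that are summable in $L^1_tL^2_x$. The finest structures used at each step must also be controlled, or the viscous term would not be small.

We do this with thin axisymmetric jets and two operations. The first doubles the speed of a jet and divides its cross-section by four. It uses three-wave interactions, driven by a weak swirl around the jet. The second changes the length of a jet. The jet spreads out along its axis, and the tension created by a rotation pulls it back to a focus. Each operation has error $\delta$, and the norms and times involved are bounded by a power of $1/\delta$. This leads to our main result.

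\begin{thm}\label{T1}
There exist $T\in(0,1)$, $C>0$ and a smooth, axisymmetric, divergence-free field $u$ on $\R^3\times[-T,0)$ with the following properties:
\begin{itemize}
\item $u(\cdot,t)$ is supported in $\{|x|\le|t|^{\frac25}|\log|t||^C\}$, and
\begin{equation}\label{rates}
\|\nabla^ku(t)\|_\infty\le|t|^{-\frac{3+2k}5}\big|\log|t|\big|^C,\qquad 0\le k\le3;
\end{equation}
\item $|u(x,t)|^2\dd x$ converges to the unit Dirac mass at the origin as $t\uparrow0$;
\item $\PP(\partial_tu+u\cdot\nabla u)\in L^1(-T,0;L^2)$, where $\PP$ is the Leray projector.
\end{itemize}
Consequently, for every $0<\alpha<\frac54$:
\begin{enumerate}
\item[(i)] Extended by zero for $t\ge0$, $u$ is a Leray--Hopf solution of \eqref{NS} with a force $f\in L^1_tL^2_\sigma$ which is smooth for $t<0$ and zero for $t\ge0$. Whenever $s<0\le t$, the right side of \eqref{EE} exceeds the left side by $\frac12$. For $\alpha=1$ the solution is suitable, and
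\begin{equation}\label{local}
(\partial_t-\Delta)\tfrac{|u|^2}2+|\nabla u|^2+\operatorname{div}\big((\tfrac{|u|^2}2+p)u\big)-f\cdot u=-\tfrac12\,\delta_{(0,0)} .
\end{equation}
\item[(ii)] The field $\tilde u(x,t)=-u(x,-t)$ is a weak solution of \eqref{NS} on $[0,T]$ with zero initial value and a force in $L^1_tL^2_\sigma$, and $\|\tilde u(t)\|_2\to1$ as $t\downarrow0$. In particular it is not a Leray--Hopf solution.
\end{enumerate}
\end{thm}

\begin{cor}\label{C1}
If $\alpha\ge\frac54$, every weak solution satisfies \eqref{EE}. If $0<\alpha<\frac54$, the pairs of initial value and force for which no Leray--Hopf solution satisfies \eqref{EE} on $[0,1]$ are dense in $L^2_\sigma\times L^1(0,1;L^2_\sigma)$.
\end{cor}

The first assertion is classical \cite{Li2}, and is included to show that the range of $\alpha$ is sharp.

\begin{rem}
By decreasing $T$, we can make $\|f\|_{L^1_tL^2_x}$ and the total viscous dissipation as small as we wish, while the lost energy remains $\frac12$. The solution belongs to $L^3_tH^s$ for all $s<\frac56$, just outside the class of \cite{CFS}. For the unforced Euler equations, Chae--Wolf \cite{CW} exclude concentration of energy at a point when $|t|\,\|\nabla u(t)\|_\infty$ is bounded. Estimate \eqref{rates} misses this condition by a power of the logarithm.
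\end{rem}

\begin{rem}
The force lies in the class used in \cite{ABC}. We do not claim that it is smooth at the singular time, or that it lies in $L^2_tH^{-\alpha}$. The case $f=0$ is not settled here.
\end{rem}

\begin{rem}
Several ingredients have a history. Shnirelman \cite{Sh} showed that planar parallel flows of equal energy and momentum can be joined by arbitrarily small forces. Proposition \ref{Pspeed} is a quantitative statement of this kind, with a different proof. The kinetic description of long waves is due to Zakharov \cite{Za}; see also \cite{Br}. The pressure law of a jet surrounded by swirl appears in \cite{LA}, and our three-wave interaction is a form of the plasma echo \cite{GOM}. The rotating body in Proposition \ref{Plength} is a slender version of Dirichlet's ellipsoid \cite{Di}.
\end{rem}

\noindent\textbf{Notation:} We use cylindrical coordinates with frame $e_r,e_\phi,e_z$ and put $y=r^2/2$. Thus $\dd x=2\pi\dd y\dd z$ for axisymmetric integrands. We write $\|\cdot\|$ for the norm of $L^2(\dd y\dd z)$, $\langle t\rangle=(1+t^2)^{1/2}$, and $\overline G$ for the mean of $G$ in its $2\pi$-periodic variable. We fix a smooth $\theta:\R\to[0,1]$ with $\theta=1$ on $(-\infty,1]$ and $\theta=0$ on $[2,\infty)$. Mollification at scale $\delta$ uses an even nonnegative kernel supported in $(-\delta,\delta)$.

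Section 2 introduces the slender system and its kinetic description. Section 3 constructs the two operations on jets. Section 4 iterates them and proves Theorem \ref{T1} and Corollary \ref{C1}.

\section{Preliminaries}
\subsection{Slender flows, chains and some elementary lemmas}

\begin{defn}
A \emph{slender flow} is a pair $(\psi,\Omega)$ of smooth, compactly supported functions of $(y,z,t)\in[0,\infty)\times\R\times[t_0,t_1]$, with $\psi=0$ at $y=0$. We set
\[
w=\psi_y,\qquad D=\partial_t+w\partial_z-\psi_z\partial_y,\qquad p=-\int_y^\infty\Omega^2\dd y' .
\]
The \emph{state} $X$ and the \emph{defect} $\cR=(\cR_1,\cR_2)$ of the flow are
\[
X=\big(w,\sqrt{2y}\,\Omega\big),\qquad \cR=\Big(Dw+p_z,\ \frac{D(2y\Omega)}{\sqrt{2y}}\Big).
\]
Periodic slender flows are defined in the same way, with $z\in\R/2\pi\mathbb Z$.
\end{defn}

A slender flow defines the field
\begin{equation}\label{lift}
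u=u_re_r+r\Omega\,e_\phi+w\,e_z,\qquad u_r=-r\,\frac{\psi_z}{2y}.
\end{equation}
It is divergence-free, and it is smooth across the axis because $\psi_z/y$ is smooth. On axisymmetric scalars, $\partial_t+u\cdot\nabla=D$. Since $\partial_rp=r\Omega^2$ balances the centrifugal term,
\begin{equation}\label{euler}
\partial_tu+u\cdot\nabla u+\nabla p=(Du_r)\,e_r+\cR_2\,e_\phi+\cR_1\,e_z .
\end{equation}
We call $\cR=0$ the slender system. The radial term will be made small by scaling.

\begin{defn}
A \emph{chain} is a finite sequence of slender flows. Let $X_i^-$ and $X_i^+$ be the initial and final states of the $i$-th flow, $1\le i\le N$, and let $\cR^{(i)}$ be its defect. Given $X,X'\in L^2(\dd y\dd z)^2$, the \emph{cost} of the chain from $X$ to $X'$ is
\[
\|X_1^--X\|+\sum_{i=1}^{N-1}\|X_{i+1}^--X_i^+\|+\|X'-X_N^+\|+\sum_{i=1}^N\int\|\cR^{(i)}(t)\|\dd t .
\]
The chain has \emph{size} at most $K$ if $N\le K$ and each flow has duration in $[K^{-1},K]$, is supported in $\{y\le K,\ |z|\le K\}$, and satisfies $\|(\psi,\Omega)\|_{C^5}\le K$.

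We write $X\lt X'$ if there is $C$ such that, for all small $\delta>0$, some chain of size at most $\delta^{-C}$ leads at cost at most $\delta$ from $X$ to a translate of $X'$ in $z$ by at most $\delta^{-C}$.
\end{defn}

The relation $\lt$ is transitive. To verify it, a cost $C\sqrt\delta$ is enough, since $\delta$ can be renamed.

\begin{lem}\label{Lscale}
For $c,\ell>0$, the transformation
\[
(\psi,\Omega)\mapsto\big((c\ell)^{-1}\psi,\ c^2\ell^{1/2}\Omega\big)(c^2\ell y,\ z/\ell,\ ct/\ell)
\]
acts on states by the isometry $S_{c,\ell}X(y,z)=cX(c^2\ell y,z/\ell)$ and preserves costs. It multiplies $\|u_r\|$ and $\int\|Du_r\|\dd t$ by $\varepsilon=c^{-1}\ell^{-3/2}$. In particular $X\lt X'$ implies $S_{c,\ell}X\lt S_{c,\ell}X'$.
\end{lem}
\begin{proof}
At corresponding points, $X$, $p$, $D$ and $u_r$ are multiplied by $c$, $c^2$, $c/\ell$ and $c\varepsilon$. The measures $\dd y\dd z$ and $\dd t$ are multiplied by $c^{-2}$ and $\ell/c$.
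\end{proof}

\begin{lem}\label{Lloc}
Let $X,X'$ depend only on $y$. If $X\lt X'$ through periodic chains, then $\one_{|z|<1/2}X\lt\one_{|z|<1/2}X'$.
\end{lem}
\begin{proof}
Take a periodic chain of cost at most $\delta$ and size at most $K$. For large $M$, choose $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi=1$ for $|z|\le\frac12-\frac1M$ and $|\chi^{(k)}|\le C_kM^k$. Replace each flow by $\chi(z)(\psi,\Omega)(y,Mz,Mt)$.

For $|z|\le\frac12-\frac1M$ the new defect is $M\cR(y,Mz,Mt)$, and this region contributes at most $C\delta$ to the cost. In the two remaining strips, of width $1/M$, the states are $O(K^C)$ and the defects are $O(MK^C)$. Each flow lasts at most $K/M$, so the strips contribute $O(K^CM^{-1/2})$. It remains to take for $M$ a large power of $1/\delta$.
\end{proof}

The flows of Section 3 will not at first have compact support in $y$. They are truncated as follows.

\begin{lem}\label{Ltrunc}
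Let $K\ge1$. Suppose that for $y\ge K$ we have $\psi=Q(z,t)$ and $2y\Omega=\Gamma$, where $\Gamma\in[0,1]$ is constant and $|Q|+|Q_z|+|Q_t|\le K$. In the non-periodic case suppose also that $\Gamma=0$, and that $Q=0$ for $|z|\ge K$. Multiply $\psi$ and $\Omega$ by $\theta(y/R)$, with $R\ge K$. Then the state and the defect are unchanged for $y\le R$, and
\[
\|\one_{y\ge R}\,w\|+\|\one_{y\ge R}\,\cR\|\le CK^3R^{-1/2}.
\]
\end{lem}
\begin{proof}
The change in $p$ does not depend on $z$. For $R\le y\le2R$ we have $p_z=0$, $w=R^{-1}Q\,\theta'(y/R)$ and $2y\Omega=\Gamma\theta(y/R)$. Hence $w$ and $\cR$ are $O(K^2/R)$ there. They vanish for $y\ge2R$.
\end{proof}

\subsection{The kinetic description and properties of free transport}

We describe a jet by the thickness $h$ of the layer which moves with axial velocity $v$. Fix a smooth function $W$ on $[-6,\infty)$ with
\[
W(v)=v\quad\text{for }v\le2,\qquad W(v)=0\quad\text{for }v\ge3 .
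\]
Let $0<\sigma<1$. Let $h(v,z,t)\ge-\sigma/2$ be smooth and vanish for $v$ outside a compact subset of $(-6,2)$. Either $h$ is periodic in $z$ and we put $\chi=1$, or $h$ has compact support and we choose $\chi(z)\in C_c^\infty$ equal to $1$ near that support. Set
\[
H=\sigma+h,\qquad Y(v,z,t)=\int_{-6}^vH\dd v',\qquad A(z,t)=\int h\dd v .
\]
The map $v\mapsto Y$ is a diffeomorphism of $[-6,\infty)$ onto $[0,\infty)$. Denote its inverse by $V(y,z,t)$, and define
\begin{equation}\label{layer}
w=\chi\,W(V),\qquad \psi=\int_0^yw\dd y' .
\end{equation}
We have $\dd y=H\dd v$, and $Y=A+\sigma(v+6)$ for $v\ge2$. For $y\ge A+9\sigma$ the function $\psi$ equals $Q=\chi\int WH\dd v$, so Lemma \ref{Ltrunc} applies. Since $H\ge\sigma/2$, the derivatives of $V$ are bounded polynomially in $1/\sigma$ and in the derivatives of $h$.

\begin{lem}\label{Llayer}
{\rm(i)} With $H$ evaluated at $v=V$,
\begin{equation}\label{DV}
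H\,DV=-\int_{-6}^V(h_t+vh_z)\dd v-\sigma\chi'\int_{-6}^VW\dd v .
\end{equation}
{\rm(ii)} If $G$ is smooth and vanishes for $v\ge4$, then
\begin{equation}\label{cake}
G(V)=-\int_{-6}^4G'(v)\one_{\{y<Y(v)\}}\dd v .
\end{equation}
If $Y$ is replaced by another function $\tilde Y\ge0$, the right side changes by at most $C_G\sup_{v\le4}|Y-\tilde Y|^{1/2}$ in $L^2(\dd y)$.
\end{lem}
\begin{proof}
Put $\Psi(v,z,t)=\chi\int_{-6}^vWH\dd v'$. From $\psi(Y,z,t)=\Psi$ we get $\psi_z=\Psi_z-wY_z$. Applying $D$ to the identity $Y(V,z,t)=y$ gives $H\,DV+Y_t+wY_z=-\psi_z$. Thus $H\,DV=-Y_t-\Psi_z$, which is \eqref{DV}.

Formula \eqref{cake} holds because $y<Y(v)$ if and only if $V<v$. The change in its right side is bounded by $C_G$ in $L^\infty$ and by $C_G\sup|Y-\tilde Y|$ in $L^1$.
\end{proof}

\begin{lem}\label{Lmix}
Let $G(v,\zeta)$ be smooth, compactly supported in $v\in(-6,2)$ and periodic in $\zeta$, with $\overline G=0$. Then, for every $n$,
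\[
\Big|\int_{-6}^vG(v',z-v't)\dd v'\Big|\le\frac{C\|G\|_{C^1}}{\langle t\rangle},\qquad
\Big|\int G(v,z-vt)\dd v\Big|\le\frac{C_n\|G\|_{C^n}}{\langle t\rangle^{n}}.
\]
\end{lem}
\begin{proof}
Write $G=\partial_\zeta G_1$ with $\overline{G_1}=0$. Then
\[
t\,G(v,z-vt)=(\partial_vG_1)(v,z-vt)-\frac{\rm d}{{\rm d}v}\big[G_1(v,z-vt)\big].
\]
Integrate in $v$. Over the whole line there is no boundary term, and the argument can be repeated.
\end{proof}

We also use stationary phase. For $G\in C_c^\infty(-4,4)$ and $\lambda\ge1$,
\begin{equation}\label{phase}
\int e^{i\lambda s^2}G(s)\dd s=\sqrt{\frac\pi\lambda}\,e^{\frac{i\pi}4}\Big(G(0)+\frac{i}{4\lambda}G''(0)+O\big(\lambda^{-2}\|G\|_{C^6}\big)\Big).
\end{equation}
This follows from Parseval's formula by expanding $e^{-i\xi^2/4\lambda}$.

\section{Concentration of jets in the corresponding slender system}

Let
\[
\mu_*(v)=\big(1-(v+1)^2\big)_+,\qquad Y_*(v)=\int_{-6}^v\mu_*\dd v' .
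\]
Define $w_*(y)\in(-2,0)$ by $Y_*(w_*(y))=y$ for $0<y<\frac43$, and put $w_*=0$ for $y\ge\frac43$. Equivalently, $w_*$ is the right side of \eqref{cake} with $G=W$ and $Y=Y_*$. The \emph{jet} of speed $c$ and length $\ell$ is the state
\[
\cJ_{c,\ell}=\big(c\,w_*(c^2\ell y)\one_{|z|<\ell/2},\ 0\big)=S_{c,\ell}\,\cJ_{1,1}.
\]
All jets have the same norm.

Throughout this section $\delta>0$ is small. The letter $K$ denotes a quantity bounded by a fixed power of $1/\delta$. It may change from line to line, but it never depends on a parameter which has not yet been fixed.

\subsection{Doubling the speed of a jet}

\begin{prop}\label{Pspeed}
We have $\cJ_{1,1}\lt\cJ_{2,1}$.
\end{prop}
\begin{proof}
By Lemma \ref{Lloc}, it suffices to join $(w_*(y),0)$ to $(2w_*(4y),0)$ through periodic chains. The second profile is obtained from the density $\mu_{**}(v)=\frac18\mu_*(v/2)$ in the same way as $w_*$ is obtained from $\mu_*$. Note that $\int v^2\mu_*=\int v^2\mu_{**}$.

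\medskip
\noindent{\bf Step 1.} \emph{Matching mass and momentum.}
We add slow fluid, which carries mass and momentum but little energy. Let $\nu_0,\nu_1$ be the mollifications of $\mu_*,\mu_{**}$ at scale $\delta$, and put $m_k=\int v^k(\nu_0-\nu_1)\dd v$. Then $m_0,m_1=O(1)$ and $m_2=O(\delta^2)$.

Fix $\varphi_0,\varphi_1,\varphi_2\in C_c^\infty(-1,1)$ such that the matrix $(\int v^j\varphi_k\dd v)_{0\le j,k\le2}$ is the identity. The function
\[
q(v)=\sum_{k=0}^2m_k\delta^{-1-k}\varphi_k(v/\delta)
\]
has moments $m_0,m_1,m_2$, and $|q|\le C_*\delta^{-2}$. Fix also $0\le\varphi\in C_c^\infty(-6,2)$ with $\varphi=1$ on $[-5,1]$, and set
\[
\nu=\delta\varphi+C_*\delta^{-2}\theta(|v|/\delta),\qquad \mu^{\rm in}=\nu_0+\nu,\qquad \mu^{\rm out}=\nu_1+q+\nu .
\]
Both densities are nonnegative, and they are at least $\delta$ on $[-5,1]$. Their moments of order $0,1,2$ agree. Hence
\begin{equation}\label{gamma}
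\mu^{\rm out}-\mu^{\rm in}=\gamma''',\qquad \gamma\in C_c^\infty\big(-\tfrac{17}4,\tfrac14\big).
\end{equation}
Each derivative of these functions is $O(K)$. Their common mass $A_0$ satisfies $\frac43\le A_0\le C/\delta$.

\medskip
\noindent{\bf Step 2.} \emph{A wave with a prescribed flux.}
Fix a real $\beta\in C_c^\infty(-5,1)$ with $\beta=1$ on $[-\frac92,\frac12]$. For large $\lambda$ and small $\kappa>0$, put
\[
b_1=\beta e^{i\lambda v^2/2},\qquad b_2=i\gamma\,e^{i(\lambda v^2+3\pi/4)},\qquad
b(v,\zeta)=\kappa\sum_{k=\pm1,\pm2}b_k(v)e^{ik\zeta},
\]
where $b_{-k}$ is the complex conjugate of $b_k$. We take $\kappa$ so small that $|b|\le\delta/4$. Define
\[
\rho(z,t)=\int b(v,z-vt)\dd v,\qquad F=\partial_z\frac1{A_0+\rho},\qquad
\Phi(v)=\int_\R\overline{F(z,t)\,b(v,z-vt)}\dd t .
\]
Here $A_0+\rho\ge1$, and $\Phi$ is supported in $[-5,1]$. By Lemma \ref{Lmix}, each derivative of $\rho$ is $O(\kappa K\lambda^C\langle t\rangle^{-n})$ for every $n$, with constants depending on $n$ and on the derivative. We claim that $\lambda$ and $\kappa$ can be fixed as powers of $\delta$ so that
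\begin{equation}\label{flux}
\big\|d^{-1}\Phi'+\gamma'''\big\|_\infty\le\frac\delta4,\qquad\text{where }d=2\pi^{3/2}\kappa^3A_0^{-3}\lambda^{-3/2}.
\end{equation}

Write $\rho=\kappa\sum_k\rho_k(t)e^{ikz}$ with $\rho_k=\int b_ke^{-ikvt}\dd v$, and expand
\begin{equation}\label{expand}
\frac1{A_0+\rho}=\frac1{A_0}-\frac\rho{A_0^2}+\frac{\rho^2}{A_0^3}-\frac{\rho^3}{A_0^3(A_0+\rho)} .
\end{equation}
A term $\sum_kG_k(t)e^{ikz}$ in \eqref{expand} contributes
\[
\kappa\sum_{k=\pm1,\pm2}ik\,b_{-k}(v)\int_\R G_k(t)e^{ikvt}\dd t
\]
to $\Phi$. Since $\int\rho_ke^{ikvt}\dd t=2\pi b_k(v)/|k|$, the linear term contributes a multiple of $\sum_k\operatorname{sgn}(k)|b_k|^2=0$. The last term contributes $O(\kappa^4K\lambda^C)$ in $C^1$.

The modes $2$ and $1$ of $\rho^2$ are $\kappa^2\rho_1^2$ and $2\kappa^2\rho_2\rho_{-1}$. Fourier inversion gives
\begin{align*}
\int\rho_1^2\,e^{2ivt}\dd t&=2\pi\int b_1(v+s)b_1(v-s)\dd s,\\
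\int\rho_2\rho_{-1}e^{ivt}\dd t&=2\pi\int b_2(v+s)b_{-1}(v+2s)\dd s .
\end{align*}
The modes $-2$ and $-1$ give the complex conjugates. Hence the quadratic term in \eqref{expand} contributes
\[
8\pi\kappa^3A_0^{-3}\int\cos\Big(\lambda s^2-\frac{3\pi}4\Big)\,G(v,s)\dd s,
\]
where
\[
G(v,s)=\gamma(v)\beta(v+s)\beta(v-s)-\beta(v)\gamma(v+s)\beta(v+2s).
\]
This function vanishes for $|s|\ge3$, and it equals $\gamma(v)-\gamma(v+s)$ for $|s|\le\frac14$. Applying \eqref{phase} to $\partial_vG(v,\cdot)$, we obtain
\[
\Phi'=-d\,\big(\gamma'''+O(K/\lambda)+O(\kappa K\lambda^C)\big).
\]
Choosing first $\lambda$ and then $\kappa$ proves \eqref{flux}. From now on these two parameters are absorbed in $K$. In particular $d^{-1}\le K$.

Let $N$ be a large integer, to be fixed at the end, and put
\[
\eta=\frac1{dN},\qquad \mu_j=\mu^{\rm in}-j\eta\,\Phi',\quad 0\le j\le N .
\]
By \eqref{gamma} and \eqref{flux}, $\mu_j$ differs from $(1-\frac jN)\mu^{\rm in}+\frac jN\mu^{\rm out}$ by at most $\delta/4$, and only on $[-5,1]$. Thus $\mu_j+b\ge0$. Moreover $\int\mu_j=A_0$, and the derivatives of $\mu_j$ are $O(K)$ uniformly in $j$ and $N$.

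\medskip
\noindent{\bf Step 3.} \emph{A flow from $\mu_j$ to $\mu_{j+1}$.}
Set
\[
\sigma=\eta^{1/2},\qquad \tau=\eta^{-4},\qquad R=\eta^{-12}.
\]
Let $h^0(v,z,t)=\mu_j(v)+b(v,z-vt)$, and define
\[
g(v,\zeta,t)=-\int_{-\infty}^t(F\,\partial_vh^0)(v,\zeta+vs,s)\dd s,\qquad h^1(v,z,t)=g(v,z-vt,t).
\]
Since $F$ does not depend on $v$, the function $h=h^0+\eta h^1$ satisfies
\begin{equation}\label{vlasov}
h_t+vh_z=-\eta\,\partial_v(Fh^0).
\end{equation}
By the rapid decay of $F$, each derivative of $g$ is $O(K)$, uniformly in time. Because $\overline F=0$, we also have
\[
\overline g(v,t)=-\partial_v\int_{-\infty}^t\overline{F(z,s)\,b(v,z-vs)}\dd s .
\]
Therefore
\begin{equation}\label{gends}
\int\overline g\dd v=0,\qquad |g(v,\zeta,-\tau)|+|\overline g(v,\tau)+\Phi'(v)|\le K/\tau .
\end{equation}
Lemma \ref{Lmix}, applied to $g-\overline g$ at each fixed time, now gives
\begin{equation}\label{area}
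A=\int h\dd v=A_0+\rho+\eta A_1,\qquad |A_1|+|\partial_zA_1|\le K\langle t\rangle^{-2}.
\end{equation}
We take $N$ so large that $\eta|h^1|\le\sigma/2$, $\sigma\le\delta$ and $A\ge\frac12$.

For $|t|\le\tau$, define $\psi$ by \eqref{layer}, and surround the jet by the swirl
\[
\Omega=\sqrt\eta\;\frac{\Theta(V)}y,\qquad \Theta(v)=1-\theta(v-2).
\]
Thus $\Theta=0$ for $v\le3$ and $\Theta=1$ for $v\ge4$. Truncate this flow at $y=R$ by Lemma \ref{Ltrunc}. The required bound on $Q=\sigma\int W\dd v+\int vh\dd v$ follows from \eqref{vlasov} and the bounds on $g$.

We estimate the defect for $y\le R$. By \eqref{DV} and \eqref{vlasov}, $H\,DV=\eta Fh^0$. This vanishes for $V\ge2$, so $\cR_2=0$, and
\[
Dw=\eta F\,\frac{h^0}H=\eta F-\eta F\,\frac{\sigma+\eta h^1}{H}.
\]
On the support of $\Theta'(V)$ we have $V=(y-A)/\sigma-6$. Differentiating the definition of $p$ gives
\[
p_z=\eta A_z\int_V^\infty\frac{(\Theta^2)'(v)}{(A+\sigma(v+6))^2}\dd v .
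\]
For $V\ge4$ both $p_z$ and $Dw$ vanish. For $3\le V\le4$, which is a layer of thickness $\sigma$, we have $|\cR_1|\le K\eta\langle t\rangle^{-2}$. For $V\le3$, \eqref{area} yields
\[
p_z=\eta A_z\big(A^{-2}+O(\sigma)\big)=-\eta F+O\big(K\eta\sigma\langle t\rangle^{-2}\big).
\]
The terms $\pm\eta F$ cancel in $\cR_1=Dw+p_z$. Since $\dd y=H\dd v$ and $H\ge\sigma/2$,
\[
\int_{\{V\le3\}}\Big(\frac{\sigma+\eta h^1}H\Big)^2\dd y\le\int_{-6}^3\frac{4\sigma^2}H\dd v\le C\sigma .
\]
Adding the contribution of $y\ge R$, we conclude that
\begin{equation}\label{burst}
\int_{-\tau}^\tau\|\cR(t)\|\dd t\le K\eta\sqrt\sigma+K\tau R^{-1/2}\le K\eta^{5/4}.
\end{equation}

Let $X_j$ be the state built by the same formulas from $h=\mu_j(v)$, including the swirl and the truncation. Let $Y_j$ be the corresponding function $Y$. By \eqref{gends} and the first estimate of Lemma \ref{Lmix},
\[
|Y(v,z,-\tau)-Y_j(v)|+|Y(v,z,\tau)-Y_{j+1}(v)|\le K/\tau .
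\]
Apply Lemma \ref{Llayer}(ii) with $G=W$ and $G=1-\Theta$, noting that the swirl is supported in $y\ge\frac12$. Together with Lemma \ref{Ltrunc}, this gives
\begin{equation}\label{jumps}
\|X(-\tau)-X_j\|+\|X(\tau)-X_{j+1}\|\le K\big(\tau^{-1/2}+R^{-1/2}\big)\le K\eta^2 .
\end{equation}

\medskip
\noindent{\bf Step 4.} \emph{The total cost.}
By \eqref{burst} and \eqref{jumps}, the $N$ flows form a chain from $X_0$ to $X_N$ of cost at most $NK\eta^{5/4}\le K\eta^{1/4}$. The swirl components of $X_0$ and $X_N$ have norm at most $C(\eta\log R)^{1/2}$. Their axial components have norm at most $KR^{-1/2}$ on $\{y\ge R\}$.

It remains to compare the profile given by \eqref{cake}, with $G=W$ and $Y=Y_0$, with $w_*$. For $v\le-2\delta$ we have $|Y_0-Y_*|\le C\delta$. So the parts of the two integrals over $v\le-2\delta$ differ by at most $C\sqrt\delta$ in $L^2(\dd y)$. Now let $Y$ be either $Y_0$ or $Y_*$. Since $\int_{2\delta}^4W'\dd v=-2\delta$, the part over $v\ge-2\delta$ is $O(\delta)$ for $y<Y(2\delta)$. It is bounded for $Y(2\delta)\le y\le Y(4)$, and it vanishes for larger $y$. As
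\[
Y(2\delta)\le C/\delta,\qquad Y(4)-Y(2\delta)\le C\delta,
\]
this part has norm at most $C\sqrt\delta$. The same argument compares the profile of $X_N$ with $2w_*(4y)$, because $|\mu_N-\mu^{\rm out}|\le\delta/4$.

Finally, take for $N$ the integer part of a large power of $1/\delta$. The total cost is then at most $C\sqrt\delta$. The numbers $N,\sigma^{-1},\tau,R$ and the derivatives of $h$ for $|t|\le\tau$ are bounded by powers of $1/\delta$. Hence so is the size of the chain.
\end{proof}

\subsection{Changing the length of a jet}

\begin{prop}\label{Plength}
For every fixed $\ell>0$ we have $\cJ_{1,1}\lt\cJ_{1,\ell}$.
\end{prop}
\begin{proof}
Put $\tau=\delta^{-1}$ and $t_*=\delta^{-2}$. Let $\nu_0$ and $\varphi$ be the mollifications of $\mu_*$ and $\one_{[-1/2,1/2]}$ at scale $\delta$, and let $\chi(z)=\theta(|z|/(10t_*))$. All flows below are truncated at $R=1/\sigma$ by Lemma \ref{Ltrunc}, where $\sigma$ is fixed at the end. This adds at most $K\sqrt\sigma$ to the cost. We say that two states are \emph{close} if their distance is at most $C\sqrt\delta+K\sqrt\sigma$.

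\medskip
\noindent{\bf Step 1.} \emph{Free streaming.}
For $|t|\le\tau$, let $\Omega=0$ and define $\psi$ by \eqref{layer} with
\[
h(v,z,t)=\ell^{-1}\varphi\Big(\frac{z-vt}\ell\Big)\nu_0(v).
\]
Then $h_t+vh_z=0$. By \eqref{DV}, the defect before truncation vanishes where $\chi'=0$. Where $\chi'\ne0$ we have $H=\sigma$, and the defect is bounded and supported in $y\le9\sigma$. So $\int\|\cR\|\dd t\le K\sqrt\sigma$. By Lemma \ref{Llayer}(ii), integrated in $z$, the state at $t=0$ is close to $\cJ_{1,\ell}$.

At $t=\pm\tau$ we have $|v-z/t|\le C\delta$ on the support of $h$. Hence
\[
\iint_{\{V\le3,\ |z|\le20t_*\}}\Big|w-\frac zt\Big|^2\dd y\dd z\le C\delta^2+K\sigma .
\]
Also $\{V\le3\}=\{y\le A+9\sigma\}$. Since $\nu_0$ is uniformly Lipschitz, $A$ differs from $\tau^{-1}\nu_0(z/t)$ by $O(\delta)$ in $L^1(\dd z)$. Thus the state at $t=\pm\tau$ is close to
\[
Z_\pm=\Big(\pm\frac z\tau\,\one_{\{y<\tau^{-1}\nu_0(\pm z/\tau)\}},\ 0\Big).
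\]
These two states do not depend on $\ell$. We use the flow with length $1$ on $[0,\tau]$, and the flow with length $\ell$ on $[-\tau,0]$. It remains to join the expanding state $Z_+$ to a translate of the contracting state $Z_-$.

\medskip
\noindent{\bf Step 2.} \emph{Reversing the expansion.}
The function $m(s)=\nu_0(s-1)$ is even and supported in $|s|\le1+\delta$. It satisfies $|m'|\le2$, and $m'(s)=-2s$ for $|s|\le1-\delta$. For $\tau\le t\le t_*-\tau$ put
\[
L=t-\delta^2t^2,\qquad s=\frac{z+t}L,\qquad U=-1+\dot L\,s,\qquad A=\frac{m(s)}L .
\]
Then $s_t+Us_z=0$ and $A_t+(UA)_z=0$, and $\chi=1$ near the support of $A$. With $\xi=(y-A)/\sigma$, define
\[
B=\int_0^y\theta(\xi)\dd y',\qquad \psi=\chi UB,\qquad \Omega=\delta L\,\chi\,\theta(\xi).
\]

In the body $\{y<A\}$ we have $\psi=Uy$, $\Omega=\delta L$ and $p_z=-\delta^2L^2A_z$. Since $U_z=\dot L/L$, we find $D(yL)=0$, so $\cR_2=0$. Moreover
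\[
\cR_1=\ddot L\,s-\delta^2m'(s)=-\delta^2\big(2s+m'(s)\big).
\]
This is $O(\delta^2)$, and it vanishes unless $|s|>1-\delta$. That part of the body has measure $O(\delta^2)$. The flow lasts less than $\delta^{-2}$, so the body contributes at most $C\delta$ to $\int\|\cR\|\dd t$.

In the layer $\{A\le y\le A+2\sigma\}$ we use $B_z=A_z(1-\theta(\xi))$ to compute
\[
\sigma D\xi=-\psi_z-A_t-wA_z=-(\chi U)_zB-A_t-\chi UA_z=(\chi U)_z(A-B).
\]
There $|A-B|\le2\sigma$, so $D\xi=O(K)$. Also
\[
p_z=-\delta^2L^2\Big(\chi^2A_z\,\theta(\xi)^2+2\chi\chi'\int_y^\infty\theta(\xi)^2\dd y'\Big)=O(K).
\]
Hence $\cR=O(K)$ in the layer, which contributes at most $K\sqrt\sigma$. For $A+2\sigma<y\le R$ the defect vanishes.

At both ends of the time interval, $L=\tau(1-\delta)$. The swirl in the body then has squared norm
\[
\iint_{\{y<A\}}2y\,\delta^2L^2\dd y\dd z=\delta^2L\int m^2\dd s\le C\delta .
\]
At $t=\tau$ we have $\dot L=1-2\delta$, and $s=1+z/\tau+O(\delta)$ on the body. So the initial state is close to $Z_+$. At $t=t_*-\tau$ we have $\dot L=-1+2\delta$, and $s=-1+(z+t_*)/\tau+O(\delta)$. Since $m$ is even, the final state is close to $Z_-(y,z+t_*)$.

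Translate the last streaming flow by $-t_*$, and take for $\sigma$ a large power of $\delta$. The three flows form a chain of cost at most $C\sqrt\delta$, whose size is bounded by a power of $1/\delta$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Write $\cE(u)=\PP(\partial_tu+u\cdot\nabla u)$. In this section $n\ge n_0$, where $n_0$ is large, and the constants do not depend on $n$.

\medskip
\noindent{\bf Step 1.} \emph{Choice of the scales.}
Propositions \ref{Pspeed} and \ref{Plength}, Lemma \ref{Lscale} and transitivity give
\[
\cJ_{1,1}\lt\cJ_{k,1/4}\qquad\text{for }k=8\text{ and }k=16 .
\]
For each $n$ and each of these $k$, choose a chain of cost at most $n^{-2}$ and size at most $n^{C_0}$. The sum over its flows of $\int\|Du_r\|\dd t+2\sup_t\|u_r\|$ is at most $n^{C_1}$. Let $\varepsilon_n$ be the largest power of $2$ not exceeding $n^{-C_1-2}$, and set
\[
\ell_n=4^{-n},\qquad c_n=\varepsilon_n^{-1}\ell_n^{-3/2}.
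\]
For large $n$, the ratio $k_n=c_{n+1}/c_n$ equals $8$ or $16$.

Apply the scaling of Lemma \ref{Lscale}, with parameters $(c_n,\ell_n)$, to the chain with $k=k_n$. After a translation, it leads from $\cJ_{c_n,\ell_n}$ centred at $z_n$ to $\cJ_{c_{n+1},\ell_{n+1}}$ centred at $z_{n+1}$, where $|z_{n+1}-z_n|\le n^{C}\ell_n$. The sequence $z_n$ converges, and we place its limit at the origin.

Now pass to fields on $\R^3$ by \eqref{lift}. The $n$-th chain becomes a finite sequence of smooth divergence-free fields, of total duration between $n^{-C}\ell_n^{5/2}$ and $n^C\ell_n^{5/2}$. Their radial scale is $(c_n^2\ell_n)^{-1/2}=\varepsilon_n\ell_n$. Therefore
\begin{equation}\label{stage}
\operatorname{supp}u\subset\{|x|\le n^C\ell_n\},\qquad \|\nabla^ku\|_\infty\le n^C\ell_n^{-\frac32-k}\quad(0\le k\le3).
\end{equation}
By \eqref{euler} and Lemma \ref{Lscale}, the integrals $\int\|\cE(u)\|_2\dd t$ and the $L^2$ jumps between consecutive fields add up to at most
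\[
C\big(n^{-2}+\varepsilon_nn^{C_1}\big)\le Cn^{-2}.
\]
The same bound holds for the jump to the first field of the next chain.

\medskip
\noindent{\bf Step 2.} \emph{Removal of the jumps.}
Between two consecutive fields, insert the linear interpolation of their end values. If it lasts a time $\vartheta$, it contributes at most the jump plus $\vartheta\sup\|u\cdot\nabla u\|_2$ to $\int\|\cE(u)\|_2\dd t$.

Next, replace each piece $u(t)$ by $u(a(t))$. Here $a$ is a smooth surjection onto the time interval of the piece, it is constant near both ends, $0\le a'\le1$, and $a'=1$ outside a set of measure $\vartheta$. Since
\[
\cE(u\circ a)=a'\,\cE(u)\circ a+(1-a')\,\PP(u\cdot\nabla u)\circ a,
\]
this adds at most another $\vartheta\sup\|u\cdot\nabla u\|_2$.

Choose $\vartheta$ sufficiently small at each stage. The durations are summable, so we obtain a smooth field $u$ on an interval $[-T,0)=\bigcup_n[t_n,t_{n+1})$. It satisfies \eqref{stage} on $[t_n,t_{n+1})$, and
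\begin{equation}\label{sum}
n^{-C}\ell_n^{5/2}\le t_{n+1}-t_n\le n^C\ell_n^{5/2},\qquad \int_{t_n}^{t_{n+1}}\|\cE(u)\|_2\dd t\le Cn^{-2}.
\end{equation}

\medskip
\noindent{\bf Step 3.} \emph{The collapse.}
By \eqref{sum}, $\cE(u)\in L^1(-T,0;L^2)$. For $t\in[t_n,t_{n+1})$ we have $n^{-C}\ell_n^{5/2}\le|t|\le n^C\ell_n^{5/2}$, so $n$ is comparable to $|\log|t||$. Thus \eqref{stage} gives the bound on the support and \eqref{rates}.

Since $\big|\frac{\rm d}{{\rm d}t}\|u\|_2\big|\le\|\cE(u)\|_2$, the norm $\|u(t)\|_2$ has a limit as $t\uparrow0$. The field $u(t_n)$ is within $Cn^{-2}$ of a jet, so this limit is $\sqrt{2\pi}\,\|\cJ_{1,1}\|>0$. Replacing $u$ by $\lambda u(x,\lambda t)$ for a suitable constant $\lambda$, and decreasing $T$, we may assume that the limit is $1$. The supports shrink to the origin. Hence $|u|^2\dd x$ converges to the unit Dirac mass, and $u(t)\rightharpoonup0$ in $L^2$.

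\medskip
\noindent{\bf Step 4.} \emph{The viscous term.}
Let $0<\alpha<\frac54$. By \eqref{rates}, the bound on the support, and interpolation,
\begin{equation}\label{Hs}
\|u(t)\|_{H^s}\le|t|^{-\frac{2s}5}\big|\log|t|\big|^C,\qquad0\le s\le3 .
\end{equation}
As $\frac{4\alpha}5<1$, both $\|u\|_{H^\alpha}^2$ and $\|(-\Delta)^\alpha u\|_2$ are integrable in time. Thus $u$ solves \eqref{NS} for $t<0$, with
\[
f=\cE(u)+(-\Delta)^\alpha u\in L^1_tL^2_\sigma,\qquad p=(-\Delta)^{-1}\operatorname{div}\operatorname{div}(u\otimes u).
\]

Extend $u$, $p$ and $f$ by zero for $t\ge0$. Because $u(t)\rightharpoonup0$ as $t\uparrow0$, the extension is a weak solution. It satisfies \eqref{EE} for $s<t<0$ and for $0\le s<t$. Letting $t\uparrow0$ in \eqref{EE} gives
\[
\frac12+\int_s^0\|(-\Delta)^{\frac\alpha2}u\|_2^2\dd t=\frac12\|u(s)\|_2^2+\int_s^0\!\!\int_{\R^3}f\cdot u\dd x\dd t .
\]
So $u$ is a Leray--Hopf solution, with the stated defect.

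By \eqref{Hs}, $u\in L^3_{t,x}$, and hence $p\in L^{3/2}_{t,x}$. For $\alpha=1$, test the classical local energy identity up to a negative time, and let that time tend to $0$. This gives \eqref{local} and completes the proof of (i).

For (ii), note that $\cE(\tilde u)(t)=\cE(u)(-t)$. Therefore $\tilde u$ solves \eqref{NS} with the force $\tilde f=\cE(\tilde u)+(-\Delta)^\alpha\tilde u\in L^1_tL^2_\sigma$. It lies in the energy class and tends weakly to $0$ as $t\downarrow0$, while its norm tends to $1$. Since the work of $\tilde f$ on $(0,t)$ tends to $0$, the energy inequality fails for small $t$. The theorem is proved.\qed

\begin{proof}[Proof of Corollary \ref{C1}]
Let $\alpha\ge\frac54$. For a test field $\phi$,
\[
\Big|\int(u\cdot\nabla u)\cdot\phi\dd x\Big|\le\|u\|_2\|\nabla u\|_{12/5}\|\phi\|_{12}\le C\|u\|_2\|u\|_{H^\alpha}\|\phi\|_{H^\alpha}.
\]
Hence every weak solution has $\partial_tu\in L^2_tH^{-\alpha}+L^1_tL^2$. The equation may then be tested against $u$, which gives \eqref{EE}.

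Now let $\alpha<\frac54$. It suffices to approximate a pair $(v_0,g)$ in which $v_0$ is smooth and compactly supported. Let $u$ be the field of Theorem \ref{T1}. For small $\lambda,T'>0$, put
\[
v(x,t)=v_0(x)+\lambda u\big(x,\lambda(t-T')\big),\qquad 0\le t<T' .
\]
Define $g'=\cE(v)+(-\Delta)^\alpha v$ on $[0,T')$ and $g'=g$ on $[T',1]$. Fix $\lambda$ and let $T'\to0$. By \eqref{Hs} and the integrability of $\|\cE(u)\|_2$, we have $\|g'-g\|_{L^1_tL^2_x}\to0$. Also $\|v(0)-v_0\|_2\to\lambda$. So the pairs $(v(0),g')$ come arbitrarily close to $(v_0,g)$.

The field $v$ is smooth and compactly supported for $t<T'$. By classical weak--strong uniqueness, every Leray--Hopf solution with data $(v(0),g')$ equals $v$ on $[0,T')$. By weak continuity its value at $T'$ is $v_0$, whereas $\|v(t)\|_2^2\to\|v_0\|_2^2+\lambda^2$ as $t\uparrow T'$. Thus \eqref{EE} fails for $s=0$ and $t=T'$.
\end{proof}

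\begin{thebibliography}{99}
\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, Non-uniqueness of Leray solutions of the forced Navier--Stokes equations, Ann. of Math. 196 (2022).
\bibitem{Br} Y. Brenier, Homogeneous hydrostatic flows with convex velocity profiles, Nonlinearity 12 (1999).
\bibitem{BD} E. Bru\`e and C. De Lellis, Anomalous dissipation for the forced 3D Navier--Stokes equations, Comm. Math. Phys. 400 (2023).
\bibitem{BV} T. Buckmaster and V. Vicol, Nonuniqueness of weak solutions to the Navier--Stokes equation, Ann. of Math. 189 (2019).
\bibitem{CIJP} M. Cadiot, A. Ionescu, H. Jia and S. Palasek, On the non-uniqueness of solutions of the axi-symmetric swirl-free Navier--Stokes equations, II, arXiv:2611.27984.
\bibitem{CW} D. Chae and J. Wolf, Energy concentrations and Type I blow-up for the 3D Euler equations, Comm. Math. Phys. 376 (2020).
\bibitem{CFS} A. Cheskidov, S. Friedlander and R. Shvydkoy, On the energy equality for weak solutions of the 3D Navier--Stokes equations, in Advances in Mathematical Fluid Mechanics, Springer, 2010.
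\bibitem{CL} A. Cheskidov and X. Luo, Anomalous dissipation, anomalous work, and energy balance for the Navier--Stokes equations, SIAM J. Math. Anal. 53 (2021).
\bibitem{CDD} M. Colombo, C. De Lellis and L. De Rosa, Ill-posedness of Leray solutions for the hypodissipative Navier--Stokes equations, Comm. Math. Phys. 362 (2018).
\bibitem{DR} L. De Rosa, Infinitely many Leray--Hopf solutions for the fractional Navier--Stokes equations, Comm. Partial Differential Equations 44 (2019).
\bibitem{Di} G. Lejeune Dirichlet, Untersuchungen \"uber ein Problem der Hydrodynamik, J. Reine Angew. Math. 58 (1861).
\bibitem{GG} G. P. Galdi and F. Gazzola, Blow-up and uniqueness of Leray--Hopf solutions to forced Navier--Stokes equations, arXiv:2606.15189.
\bibitem{GYSHA} R. J. George, C. Yang, P. Song, T. Y. Hou and A. Anandkumar, Formalizing Leray--Hopf nonuniqueness for the unforced Navier--Stokes equations, arXiv:2612.04720.
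\bibitem{GOM} R. W. Gould, T. M. O'Neil and J. H. Malmberg, Plasma wave echo, Phys. Rev. Lett. 19 (1967).
\bibitem{HWY} T. Y. Hou, Y. Wang and C. Yang, Nonuniqueness of Leray--Hopf solutions to the unforced incompressible 3D Navier--Stokes equation, arXiv:2509.25116.
\bibitem{JS} H. Jia and V. \v Sver\'ak, Local-in-space estimates near initial time for weak solutions of the Navier--Stokes equations and forward self-similar solutions, Invent. Math. 196 (2014).
\bibitem{KMS} C. Khor, C. Miao and X. Su, Nonuniqueness of Leray--Hopf solutions to the forced fractional Navier--Stokes equations in three dimensions, up to the J. L. Lions exponent, arXiv:2306.06358.
\bibitem{LMZ} B. Lai, C. Miao and X. Zheng, Forward self-similar solutions of the fractional Navier--Stokes equations, Adv. Math. 352 (2019).
\bibitem{Ler} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, Acta Math. 63 (1934).
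\bibitem{LS} T. M. Leslie and R. Shvydkoy, The energy measure for the Euler and Navier--Stokes equations, Arch. Ration. Mech. Anal. 230 (2018).
\bibitem{Li1} J.-L. Lions, Sur la r\'egularit\'e et l'unicit\'e des solutions turbulentes des \'equations de Navier Stokes, Rend. Sem. Mat. Univ. Padova 30 (1960).
\bibitem{Li2} J.-L. Lions, Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires, Dunod, Paris, 1969.
\bibitem{LA} T. S. Lundgren and W. T. Ashurst, Area-varying waves on curved vortex tubes with application to vortex breakdown, J. Fluid Mech. 200 (1989).
\bibitem{NRS} J. Ne\v cas, M. R\r u\v zi\v cka and V. \v Sver\'ak, On Leray's self-similar solutions of the Navier--Stokes equations, Acta Math. 176 (1996).
\bibitem{Sh} A. Shnirelman, On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid, Journ\'ees \'Equations aux D\'eriv\'ees Partielles (1999).
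\bibitem{Tao} T. Tao, Finite time blowup for an averaged three-dimensional Navier--Stokes equation, J. Amer. Math. Soc. 29 (2016).
\bibitem{Ts} T.-P. Tsai, On Leray's self-similar solutions of the Navier--Stokes equations satisfying local energy estimates, Arch. Ration. Mech. Anal. 143 (1998).
\bibitem{Za} V. E. Zakharov, Benney equations and quasiclassical approximation in the method of the inverse problem, Funct. Anal. Appl. 14 (1980).
\end{thebibliography}

\end{document}
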